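\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float,algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\Send}{\mathsf{Send}}

\begin{document}

\title{The Optimal Overhead of Noisy Broadcast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the noisy broadcast model, processors speak in a fixed order and every
reception is corrupted independently with probability $p$. When $n$ processors
only want to exchange their input bits, noise costs a factor of
$\Theta(\log\log n)$ under bit flips [Gallager '88; Goyal, Kindler, Saks '08]
and $O(\log^* n)$ under erasures [Grossman, Haeupler, Mohanty '18]. For
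arbitrary protocols with $T$ broadcasts, [Efremenko, Kol, Paramonov, Saxena '21]
gave a simulation with overhead $\tilde O(\sqrt{\log T})$, and a lower bound of
$\Omega(\sqrt{\log T})$ over an alphabet of polynomial size. Over bits, the
lower bound remained $\Omega(\log\log T)$.

We show that the optimal overhead over bits is $\Theta(\sqrt{\log T})$, under
erasures and under flips. More generally, for all $p\le 1/3$ and $b\ge a$, the
optimal overhead for simulating $a$-bit broadcasts by noisy $b$-bit broadcasts
is, up to absolute constant factors,
\[
\left\lceil\sqrt{\frac{\log T}{\log(1/p)\,\bigl(1+(\log b)/a\bigr)}}\;\right\rceil .
\]
\end{abstract}

\section{Introduction}

Distributed algorithms are usually designed for reliable channels, and one would
like to know how much longer they must run when the channels are noisy.
El Gamal \cite{ElG} proposed a model in which to ask this for broadcast networks.
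Processors take turns according to a fixed schedule. The speaker sends a bit to
everybody, and each listener's copy is corrupted independently with some constant
probability.

The most studied task in this model is for $n$ processors to learn each other's
input bits. If corrupted bits are flipped, this takes $\Theta(n\log\log n)$
broadcasts \cite{Gal,GKS}. Grossman, Haeupler and Mohanty \cite{GHM} considered
\emph{erasures}, where a corrupted bit is replaced by `?'. They showed that
$O(\log^* n)$ broadcasts per processor are then enough, and that $O(1)$ are enough
over an alphabet of polynomial size. It follows that protocols in which all
processors speak at once can be protected from erasures almost for free.

In a general protocol, each broadcast may depend on the one just before it. In
this paper we determine the \emph{overhead} of noise for general protocols, that
is, the factor by which a protocol with $T$ broadcasts must grow in the worst
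case. For bit flips it was known to lie between $\Omega(\log\log T)$ \cite{GKS}
and $\tilde O(\sqrt{\log T})$ \cite{EKPS21}. For bit erasures we know of no
earlier superconstant lower bound.

\subsection{Our results}

We show that over bits, at any constant noise rate, the overhead is
$\Theta(\sqrt{\log T})$. The answer is the same for erasures and for flips, so
the gap between the two that was found in \cite{GHM} disappears for general
computation.

In fact we find the dependence on the noise rate and on both alphabets. Suppose
the original protocol broadcasts $a$-bit words, the simulation broadcasts $b$-bit
words with $b\ge a$, and the noise rate is $p\le1/3$. Put
\begin{equation}\label{eq:params}
\Lambda=\frac{\log T}{\log(1/p)},\qquad \rho=1+\frac{\log b}{a}.
\end{equation}
Then the overhead is $\Theta(\lceil\sqrt{\Lambda/\rho}\,\rceil)$, with absolute
constants (Corollary~\ref{cor:main}). For constant $p$ this has the following
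consequences.
\begin{itemize}
\item If the two alphabets are equal, the overhead is $\Theta(\sqrt{\log T})$
whatever their size.
\item If a binary protocol is simulated over an alphabet of size $T^{\Theta(1)}$,
the overhead is still $\Theta(\sqrt{\log T/\log\log T})$.
\item Binary protocols can be simulated with constant overhead if and only if each
broadcast may carry $T^{\Omega(1)}$ \emph{bits}.
\end{itemize}

The lower bound is proved in Section~\ref{sec:lower}. It holds even for predicting
one bit, the parity of the transcript, with advantage $\exp(-T^{1/4})$. For bits,
the idea is as follows. In pointer chasing, information must travel from the first
processor to the last, so with overhead $k$ it travels at average speed at least
$1/k$. We place a barrier at a random position ahead of it and move the barrier
forward at a somewhat lower speed. Only $O(k)$ broadcasts are made by processors
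standing on the barrier, and $O(k)$ erasures deprive each of them of recent
information. The processors can still cross the barrier by guessing the bits they
missed. However, an entropy argument shows that with probability $e^{-O(k)}$ all
such attempts fail. Hence a barrier holds with probability $p^{O(k^2)}$. We
construct $T^{\Omega(1)}$ barriers on disjoint sets of processors and show that
their effects multiply.

The matching simulation is given in Section~\ref{sec:upper}. It is deterministic,
and it works even if an adversary chooses the contents of the corrupted
receptions. A leader extends a guess for the transcript, and rewinds when someone
objects. The difficulty is to detect a single objection among many noisy ones at
constant cost per processor. We use the fact that a processor whose turn was $d$
positions ago has had the same opinion for the last $d$ steps, so its listeners
already hold $d$ samples of that opinion.

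\subsection{Related Work}

The closest work is by Efremenko, Kol, Paramonov and Saxena \cite{EKPS21}, who
identified $\sqrt{\log T}$ as the scale of this problem. They give a simulation
with overhead $\tilde O(\sqrt{\log T})$ for every alphabet, and an
$\Omega(\sqrt{\log T})$ lower bound for pointer chasing with $T=n$ over an
alphabet of polynomial size. That lower bound does not pass to bits by writing the
symbols in binary, because a block of $\Theta(\log T)$ bits from one speaker can
be protected by an ordinary code at constant rate. Relative to \cite{EKPS21}, our
contributions are the lower bound for small alphabets, the removal of the
lower-order factors from the upper bound, and the tight dependence on $p$, $a$
and $b$.

The fixed schedule is essential. If processors may decide adaptively when to
speak, at the risk of collisions, then fixed-order protocols can be simulated with
constant overhead \cite{EKS18}. Our lower bound therefore separates the two kinds
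of simulation by a factor of $\sqrt{\log T}$ over bits. The case in which the
noiseless protocol is itself adaptive is studied in \cite{EKPS23,EKPS25}. For
networks of point-to-point links, see \cite{RS,BEGH,GK}.

Several of our ingredients come from earlier work. Delaying a pointer by bursts of
noise is the idea behind the lower bounds of \cite{BEGH,GK,EKPS21}. Tracking the
entropy of the pointers not yet reached is the usual way to analyze pointer
chasing \cite{NW}. Lemma~\ref{lem:product} is a version of the product theorems
for decision trees \cite{NRS,Sha}. In the simulation, cutting a protocol into
chunks and rewinding after errors go back to Schulman \cite{Sch}, and were used
for broadcast in \cite{EKS18}. Using other processors as relays goes back to
Gallager \cite{Gal}. Letting an adversary control randomly chosen receptions is
due to Feige and Kilian \cite{FK}.

\subsection{Notation and conventions}

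We write $[n]=\{1,\dots,n\}$, $\log$ for the base 2 logarithm, and
$\Gamma=\{0,1\}^a$. Throughout, $T\ge2$, $1\le a\le b$, $0<p\le1/3$, and
$\Lambda,\rho$ are as in \eqref{eq:params}. All implied constants are absolute.

\textbf{The Computational Model:} Each of $n$ processors holds a private input
from an arbitrary set. A protocol of \emph{length} $T$ has a \emph{schedule} that
names one speaker for each time $t\in[T]$. The schedule does not depend on the
inputs, the coins or the noise. At time $t$ the speaker broadcasts a word that
depends on its input, on private and shared coins, and on what it has received so
far. The sequence of words broadcast is the \emph{transcript}. We assume that the
noiseless protocol to be simulated is deterministic, since its coins can be made
part of the inputs. We also assume that each of its processors speaks, so that
$n\le T$.

\begin{definition}
A \emph{reception} is a pair consisting of a time and a processor. In the
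\emph{noisy broadcast model}, each reception is \emph{hit} independently with
probability $p$. A reception that is not hit delivers the word that was sent. A
reception that is hit delivers
\begin{itemize}
\item the symbol `?', under \emph{erasure noise};
\item an independent uniformly random word, under \emph{substitution noise};
\item any word or `?', chosen by an adversary who knows the inputs and all the
hits, under \emph{adversarial noise}.
\end{itemize}
A noisy protocol \emph{simulates} a noiseless protocol $\Pi$ on the same
processors if, for every input, with probability at least $2/3$ all processors
output the transcript of $\Pi$. The \emph{overhead} for $(T,p,a,b)$ is the least
$k$ such that every $\Pi$ of length $T$ with $a$-bit words has a simulation of
length at most $kT$ with $b$-bit words.
\end{definition}

Erasure noise is the mildest of the three, since a receiver can replace `?' by a
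random word, and adversarial noise is the harshest. Flipping bits with probability
$\epsilon$ is substitution noise with $p=2\epsilon$. Our bounds extend to every
constant erasure probability below $1$ and every constant flip probability below
$1/2$. Indeed, constantly many repetitions lower the noise rate, and receivers can
raise it themselves.

\textbf{Error Correcting Codes:} By the Gilbert--Varshamov bound, over every
alphabet and for every $r$ there is a code that maps $r$ symbols to $6r$ symbols
and has relative distance at least $1/4$.

\section{An $\Omega(\sqrt{\log T})$ lower bound for every alphabet}
\label{sec:lower}

In a \emph{pointer chasing} protocol, the speaker at time $t$ holds an arbitrary
function $F_t:\Gamma^{t-1}\to\Gamma$ as part of its input, and broadcasts the
value of $F_t$ on the transcript so far. Such a protocol is determined by its
schedule.

\begin{theorem}\label{thm:lower}
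There is a constant $c>0$ with the following property. Let $k\ge1$ be an integer
with $k^2\rho\le c\Lambda$. Then there is a pointer chasing protocol $\Pi$ of
length $T$ with $a$-bit words such that, for every protocol of length at most $kT$
with $b$-bit words under erasure noise and for every processor, there is an input
on which that processor outputs the parity of all bits in the transcript of $\Pi$
with probability at most $\frac12+\exp(-T^{1/4})$.

If $k^2\rho^2\le c\Lambda$, then $\Pi$ can be taken to have $T$ processors who
speak once each.
\end{theorem}

When $a=b$ we have $\rho\le2$, so the last sentence covers ordinary pointer
chasing over bits.

Since $\Lambda\le\log T$, the hypothesis gives $k^2\rho\le c\log T$. By taking $c$
small, we may thus assume that $T$ exceeds any given constant. Set
\[
\ell=\left\lceil\frac{20+2\log b}{a}\right\rceil\le21\rho,\qquad
q=2^{a\ell},\qquad \lambda=\frac{16}{q}.
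\]
We have $\sqrt q\ge2^{10}b$ and $\sqrt q\ge2^{\ell/2}\ge\ell/2$, and therefore
\begin{equation}\label{eq:lambda}
b\lambda\ell\le1/32 .
\end{equation}

\textbf{The hard protocol:} The protocol $\Pi$ has $S=\lfloor T/(3\ell)\rfloor$
disjoint groups of processors, called \emph{stations}, which speak one after
another. A station consists of one \emph{anchor}, who speaks $\ell$ times in a
row, followed by $2\ell$ \emph{singles}, who speak once each. The last $T-3\ell S$
broadcasts are made by additional processors who speak once each.

A \emph{link} is either the anchor of a station or a set of $\ell$ of its singles.
In both cases it makes $\ell$ broadcasts in $\Pi$. Together these form its
\emph{value}, which lies in the set $V=\Gamma^\ell$ of size $q$. A \emph{chain} is
a sequence of links, numbered $1,\dots,D$, that lie in strictly increasing
stations. A \emph{random input} for the chain consists of independent uniformly
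random functions $f_d:V^{d-1}\to V$. The processors of link $d$ are given the
inputs that make its value
\[
y_d=f_d(y_1,\dots,y_{d-1}).
\]
That is, each of the link's $\ell$ functions $F_t$ reads the values of the earlier
links from the transcript and returns one coordinate of $f_d$. Let
$\chi\in\{\pm1\}$ be the parity of all bits of $y_1,\dots,y_D$, written as a sign.

We first study one chain in the absence of noise. Fix a sequence of \emph{slots},
each owned by one of the links. In a \emph{chain protocol}, a $b$-bit word is
written in each slot. If the owner is link $d$, this word is a function of $f_d$
and of all earlier words. The \emph{bias} of the chain protocol is
\[
\E\,\bigl|\,\E[\chi\mid\text{all words}]\,\bigr|.
\]
The next lemma bounds what the links can gain by guessing the earlier values.

\begin{lemma}\label{lem:chain}
Divide the slots into $D$ consecutive, possibly empty, \emph{epochs}. Let
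$n_{d,e}$ be the number of slots of link $d$ in epoch $e$, and define the
\emph{weight} of link $d$ as
\[
w_d=b\sum_{e\le d}n_{d,e}\,\lambda^{d-e}.
\]
If $w_d\le1/8$ for all $d$, then every chain protocol has bias at most
$1-\frac12\exp(-2\sum_d w_d)$.
\end{lemma}

\begin{proof}
For the analysis, we reveal $y_e$ just after epoch $e$. Let $\mathcal G_e$ consist
of $y_1,\dots,y_{e-1}$ and the words of the epochs before $e$. Let $\mathcal F_e$
consist of $\mathcal G_e$ and the words of epoch $e$. Thus
$\mathcal G_{e+1}=(\mathcal F_e,y_e)$. Fixing a prefix of the words and a prefix
of $(y_1,\dots,y_D)$ imposes a separate constraint on each $f_d$. Hence the
functions $f_d$ stay independent under any such conditioning.

Call $e$ \emph{lucky} if the value that $y_e$ takes had probability more than
$8/q$ given $\mathcal F_e$. Let $A_e$ be the event that none of $1,\dots,e-1$ is
lucky, and let $\alpha_e=\Pr[A_e]$. The event $A_e$ is determined by
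$\mathcal G_e$, and $\alpha_1=1$.

The \emph{deficiency} of a distribution on a finite set $U$ is $\ln|U|$ minus its
entropy in nats. For $e\le d$, consider the restriction of $f_d$ to the arguments
that begin with $y_1,\dots,y_{e-1}$. Let $K'_{d,e}$ be the deficiency of its
conditional distribution given the value of $\mathcal G_e$, and let $K_{d,e}$ be
the same given the value of $\mathcal F_e$. These are nonnegative random
variables, and $K'_{d,1}=0$. We claim that
\begin{align}
\E[K_{d,e}\mid\mathcal G_e]&\le K'_{d,e}+b\,n_{d,e}
 &&(e\le d),\label{eq:k1}\\
\E[K'_{d,e+1}\mathbf 1_{e\text{ not lucky}}\mid\mathcal F_e]&\le\tfrac8q\,K_{d,e}
 &&(e<d),\label{eq:k2}\\
\Pr[d\text{ lucky}\mid\mathcal F_d]&\le K_{d,d}.\label{eq:k3}
\end{align}

For \eqref{eq:k1}, reveal the words of epoch $e$ one at a time. By independence, a
word of another link does not change the distribution of $f_d$. A word of link $d$
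lowers the entropy of the restriction by at most $b\ln2\le b$ in expectation.

For \eqref{eq:k2}, fix $\mathcal F_e$ and split the restriction into $q$ parts
according to the $e$th coordinate $v$ of the argument. Let $K^v$ be the deficiency
of part $v$. Subadditivity of entropy gives $\sum_vK^v\le K_{d,e}$. Since $y_e$ is
independent of $f_d$, we have $K'_{d,e+1}=K^{y_e}$. Every value of $y_e$ for which
$e$ is not lucky has probability at most $8/q$, and \eqref{eq:k2} follows.

For \eqref{eq:k3}, note that the restriction for $e=d$ is $y_d$ itself. Let
$P_v=\Pr[y_d=v\mid\mathcal F_d]$. Then $K_{d,d}=\frac1q\sum_v\psi(qP_v)$, where
$\psi(u)=u\ln u-u+1$. The function $\psi$ is nonnegative, and $\psi(u)\ge u$ for
$u\ge8$. Hence $K_{d,d}\ge\sum_{v:P_v>8/q}P_v$.

Now let $\kappa_{d,e}=\E[K_{d,e}\mathbf 1_{A_e}]$ and $\kappa_{d,0}=0$. By
\eqref{eq:k1} and \eqref{eq:k2}, we have
$\kappa_{d,e}\le\frac8q\kappa_{d,e-1}+b\,n_{d,e}\alpha_e$. Therefore
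\begin{equation}\label{eq:kappa}
\kappa_{d,d}\le b\sum_{e\le d}(8/q)^{d-e}\,n_{d,e}\,\alpha_e .
\end{equation}
We show by induction on $d$ that
\begin{equation}\label{eq:ind}
\kappa_{d,d}\le w_d\alpha_d\qquad\text{and}\qquad
\alpha_{d+1}\ge(1-w_d)\alpha_d .
\end{equation}
The second inequality for smaller indices gives $\alpha_e\le2^{d-e}\alpha_d$ for
all $e\le d$. Substituting this into \eqref{eq:kappa} gives the first inequality.
The second follows because $\alpha_d-\alpha_{d+1}\le\kappa_{d,d}$ by
\eqref{eq:k3}.

From \eqref{eq:ind} we get $\alpha_D\ge\exp(-2\sum_dw_d)$ and
$\E[K_{D,D}\mid A_D]\le1/8$. Recall that $\mathcal F_D$ contains all the words and
$y_1,\dots,y_{D-1}$. The parity of a uniform element of $V$ is unbiased, so
Pinsker's inequality gives $|\E[\chi\mid\mathcal F_D]|\le\sqrt{2K_{D,D}}$. By
Jensen's inequality, the right side has mean at most $1/2$ given $A_D$. The bias
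is therefore at most $\E|\E[\chi\mid\mathcal F_D]|\le1-\alpha_D/2$.
\end{proof}

Next we show that chains with independent inputs cannot help each other.

\begin{lemma}\label{lem:product}
Consider $M$ chains with independent random inputs and parities
$\chi_1,\dots,\chi_M$. Fix a sequence of slots, each owned by a link of one of the
chains. Suppose each word is a function of its owner's input and of all earlier
words, from all chains. Let $\beta_i$ be the largest bias of a chain protocol for
chain $i$ on its own subsequence of slots. Then
\[
\E\,\bigl|\,\E[\chi_1\cdots\chi_M\mid\text{all words}]\,\bigr|
\le\beta_1\cdots\beta_M .
\]
\end{lemma}

\begin{proof}
For a nonempty set $X$ of inputs of chain $i$, let $\beta_i(u,X)$ be the largest
bias that chain $i$ can achieve on its own, using only its slots after the $u$th,
when its input is uniform on $X$. Any rule for its next word partitions $X$. If
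$X'$ is the part that contains a uniform element of $X$, then
$\E\,\beta_i(u+1,X')\le\beta_i(u,X)$. This is because the chain could use that
rule and continue optimally.

Given any prefix of the joint sequence of words, the inputs are uniform on a
product set $X_1\times\dots\times X_M$, and the next word partitions only one
factor. Let $u_i$ be the number of slots that chain $i$ has used. Then
$\prod_i\beta_i(u_i,X_i)$ is a supermartingale. It starts at $\prod_i\beta_i$ and
ends at
$\prod_i|\E_{X_i}\chi_i|=|\E[\chi_1\cdots\chi_M\mid\text{all words}]|$.
\end{proof}

We now fix a noisy protocol of length at most $kT$. From here on, times and
broadcasts refer to this protocol. Let
\[
N=\lfloor S/6\rfloor\ge\frac{T}{20\ell},\qquad g=20k\ell ,
\]
so that $kT\le gN$. The \emph{phase} of time $t$ is
$\ph(t)=\lceil t/g\rceil\in[N]$.

A processor that has heard nothing for several phases could have made its
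broadcast before those phases began. Erasures thus let us move broadcasts earlier,
and this is how we will make the weights in Lemma~\ref{lem:chain} small.

\begin{definition}
A \emph{trap} consists of a chain, a set $E$ of receptions by processors of the
chain, and an integer $\ph'(t)\le\ph(t)$ for each time $t$ at which a processor of
the chain speaks, such that:
\begin{enumerate}
\item[(a)] for each such $t$, the set $E$ contains all receptions by the speaker
of $t$ in the phases $\ph'(t)+1,\dots,\ph(t)$;
\item[(b)] if these times are sorted lexicographically by $(\ph'(t),t)$ and
regarded as slots, each owned by the link of its speaker, then every chain
protocol has bias at most $1-\frac12e^{-16k}$.
\end{enumerate}
We allow $\ph'(t)\le0$. Phases that are not positive contain no receptions.
\end{definition}

\begin{lemma}\label{lem:trap}
Among any $3N$ stations there is a trap that uses at most $T^{0.55}$ stations and
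has $|E|\le4800k^2\ell$.
\end{lemma}

\begin{proof}
Number the given stations $1,\dots,3N$ in their order in $\Pi$. Put
$L=\lceil\log(kT)\rceil+1$ and $R=\lceil\sqrt T\,\rceil$.

\textbf{Choosing the barrier:} For an offset $x\in\{N+1,\dots,2N\}$, the position
of the barrier at time $t$ is $\pi(t)=x+\ph(t)$. It satisfies $N<\pi(t)\le3N$. A
broadcast made at time $t$ by a processor of station $j$ has \emph{lead}
$s(t)=j-\pi(t)$. Let $W_j$ be the sum of $2^{-s(t)}$ over the broadcasts of
station $j$ with $s(t)\ge0$. Let $Z$ be the number of broadcasts of the $3N$
stations with $0\le s(t)<RL$.

A given broadcast has a given lead for at most one offset. So for a uniformly
random offset, $\E\sum_jW_j\le2kT/N\le2g$ and $\E Z\le gRL$. By Markov's
inequality we can fix an offset for which
\begin{equation}\label{eq:offset}
\sum_jW_j\le6g=120k\ell\qquad\text{and}\qquad Z\le3gRL .
\end{equation}

\textbf{Choosing a link in each station:} Call station $j$ \emph{quiet} if
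$W_j\le\ell$, and \emph{loud} otherwise. A quiet station makes at most $\ell$
broadcasts of lead $0$, so at least $\ell$ of its singles make none. We take
$\ell$ such singles as its link, and put $r_j=0$. In a loud station we take the
anchor as the link, and put $r_j=\lceil W_j/\ell\rceil\le2W_j/\ell$. By
\eqref{eq:offset}, $\sum_jr_j\le240k<N$.

For a broadcast at time $t$ by the link of station $j$, define
\[
\pi'(t)=\begin{cases}j-r_j&\text{if }0\le s(t)<r_j,\\
\pi(t)&\text{otherwise,}\end{cases}
\qquad s'(t)=j-\pi'(t),\qquad \ph'(t)=\pi'(t)-x .
\]
Then $1\le\pi'(t)\le\pi(t)$, and $s'(t)\ge0$ exactly when $s(t)\ge0$.

Let $r=\max(r_j,1)$, so that $W_j\le r\ell$. If $s(t)\ge0$, then $s'(t)\ge s(t)$
and $s'(t)\ge r$. For a quiet station the latter holds by our choice of singles.
Since $2\lambda\le1/2$, we get
\[
\lambda^{s'(t)}\le(2\lambda)^r\,2^{-s(t)}\le\frac{2\lambda}{r}\,2^{-s(t)} .
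\]
Summing over the broadcasts of this link with $s(t)\ge0$ and using
\eqref{eq:lambda} gives
\begin{equation}\label{eq:linkweight}
b\sum_t\lambda^{s'(t)}\le\frac{2b\lambda W_j}{r}\le\frac{W_j}{16r\ell}
\le\frac1{16}\min\Bigl(1,\frac{W_j}{\ell}\Bigr).
\end{equation}

\textbf{Discarding most stations:} Let $J\subseteq[3N]$ consist of
\begin{itemize}
\item the number $3N$ and all multiples of $R$ in $[3N]$;
\item for each broadcast $t$ of a chosen link with $0\le s'(t)<RL$, the elements
of $[3N]$ in the interval $[\pi'(t),\pi'(t)+L)$.
\end{itemize}
There are at most $Z$ broadcasts of the latter kind. Since $g$ and $L$ are
$O(\log T)$,
\[
|J|\le1+3N/R+3gRL^2=O(\sqrt T\log^3T)\le T^{0.55}.
\]
Our chain consists of the links of the $D=|J|$ stations in $J$. For each loud
$j\in J$, we put into $E$ the receptions of its anchor at all times $t$ with
$j-r_j<\pi(t)\le j$. Then (a) holds, and $|E|\le g\sum_jr_j\le4800k^2\ell$.

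\textbf{Bounding the weights:} Assign the broadcast at time $t$ to the epoch
\[
e(t)=1+|J\cap[1,\pi'(t))| .
\]
This is nondecreasing in $\ph'(t)$, and it is at most $D$ because $3N\in J$. The
link of station $j\in J$ has index $d=1+|J\cap[1,j)|$ in the chain. Its broadcasts
with $s(t)<0$ have $e(t)>d$, so they do not contribute to $w_d$. Its other
broadcasts satisfy
\[
d-e(t)=|J\cap[\pi'(t),j)|\ge\min(s'(t),L).
\]
Indeed, if $s'(t)\ge RL$, the interval contains $L$ multiples of $R$. Otherwise
its first $\min(s'(t),L)$ elements were put into $J$.

Thus $w_d$ is at most the left side of \eqref{eq:linkweight}, plus $b\lambda^L$
for each broadcast of the link. Over the whole chain, these extra terms add up to
at most $kT\cdot b\lambda\cdot2^{-(L-1)}\le1/32$. It follows that $w_d\le1/8$ for
all $d$. By \eqref{eq:offset}, also $\sum_dw_d\le120k/16+1/32\le8k$. Now (b)
follows from Lemma~\ref{lem:chain}.
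\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Set aside the station, if any, that contains the processor giving the output.
Apply Lemma~\ref{lem:trap} repeatedly, each time to $3N$ stations not used by the
earlier traps. Since $S-1-3N\ge S/2-1\ge T^{0.95}$, we obtain
$M=\lceil T^{0.4}\rceil$ traps on disjoint sets of stations. Give their chains
independent random inputs, and let every other function $F_t$ be identically zero.
The parity of the transcript of $\Pi$, as a sign, is then $\chi_1\cdots\chi_M$.

Say that a trap is \emph{sprung} if all receptions in its set $E$ are erased.
These events involve different receivers, so they are independent. They are also
independent of the inputs. If $c$ is small enough, then
\[
\Pr[\text{a given trap is sprung}]\ge p^{4800k^2\ell}\ge T^{-0.05}
\qquad\text{and}\qquad \tfrac12e^{-16k}\ge T^{-0.05}.
\]

Fix the coins, the set of erased receptions, and the inputs of the traps that are
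not sprung. The word sent at time $t$ is now a function of the speaker's input and
of the earlier words that were not erased for that speaker. If the speaker belongs
to the chain of a sprung trap, let $\ph'(t)$ be given by that trap. For all other
times let $\ph'(t)=\ph(t)$. By (a), the word at time $t$ depends only on words at
times $t'<t$ with $\ph(t')\le\ph'(t)$. Each such $t'$ has $\ph'(t')\le\ph'(t)$.
Hence, when all times are sorted by $(\ph'(t),t)$, each word depends only on words
that precede it.

Processors outside the sprung chains have fixed inputs. Their words are therefore
functions of the preceding words of the sprung chains, and can be omitted. What
remains is a protocol as in Lemma~\ref{lem:product}, and the output is a function
of its words. Suppose $U$ traps are sprung. By (b) and Lemma~\ref{lem:product},
the correlation between the output, as a sign, and $\chi_1\cdots\chi_M$ is at most
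$(1-T^{-0.05})^U$. Averaging over everything we fixed bounds the correlation by
\[
\E\,(1-T^{-0.05})^U\le(1-T^{-0.1})^M\le\exp(-T^{0.3}).
\]
So the output is correct with probability at most $\frac12+\exp(-T^{1/4})$ on a
random input, and hence on some input.

For the last statement of the theorem, replace each anchor by $\ell$ processors
who speak once each. Whenever the proof of Lemma~\ref{lem:trap} puts a reception
of the anchor into $E$, put in the receptions of all $\ell$ of them. The only
change is that now $|E|\le4800k^2\ell^2$. Under the stronger hypothesis, we still
have $p^{|E|}\ge T^{-0.05}$.
\end{proof}

\section{An $O(\sqrt{\log T})$ algorithm for simulating any protocol}
\label{sec:upper}

We now match the lower bound, under the harshest of the three kinds of noise.

\begin{theorem}\label{thm:upper}
Every protocol $\Pi$ of length $T$ with $a$-bit words has a deterministic
simulation under adversarial noise that uses
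$O(T\lceil\sqrt{\Lambda/\rho}\,\rceil)$ broadcasts of $b$-bit words, and fails
with probability at most $T^{-3}$.
\end{theorem}

All communication goes through the following subroutine.

\begin{lemma}\label{lem:send}
For every $r\ge1$ there is a procedure $\Send_r$ by which a processor sends a
message of $r$ words using $O(r)$ broadcasts. Each receiver decodes the message
correctly unless it is \emph{jammed} at that receiver. This event depends only on
which of the receiver's receptions during the procedure are hit, and it has
probability at most $p^{200r}$.
\end{lemma}

\begin{proof}
\textbf{Algorithm:} Encode the message into $6r$ words using a code of relative
distance $1/4$, and broadcast each word $\gamma$ times. A receiver takes the most
frequent word in each position and finds the nearest codeword.

\textbf{Analysis:} Call a position damaged if at least half of its $\gamma$ copies
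are hit. This has probability at most $(4p(1-p))^{\gamma/2}\le p^{\gamma/20}$,
since $4p^{0.9}(1-p)\le1$ for $p\le1/3$. Say that the message is jammed if at
least $3r/4$ positions are damaged. Otherwise decoding succeeds. Jamming has
probability at most $2^{6r}p^{3\gamma r/80}$, which is at most $p^{200r}$ for a
large enough constant $\gamma$.
\end{proof}

In this section we use the parameters
\[
m=\min\Bigl\{\lceil\Lambda\rceil,\;
1+\Bigl\lfloor\frac{\log(b/a)}{2a}\Bigr\rfloor\Bigr\},\qquad
k=\bigl\lceil\sqrt{\Lambda/m}\,\bigr\rceil,\qquad N=2k .
\]
The second term in the minimum is at least $\max(1,(\rho-2)/2)\ge\rho/4$. If the
first term is the minimum, then $k=1$. Consequently
\begin{equation}\label{eq:upparams}
k=O\bigl(\lceil\sqrt{\Lambda/\rho}\,\rceil\bigr),\qquad p^{k^2m}\le1/T,\qquad
km\le2\lceil\Lambda\rceil\le2T .
\end{equation}

A \emph{layer} is a run of $m$ consecutive broadcasts of $\Pi$, and a \emph{chunk}
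is a run of $k$ layers. We pad $\Pi$ with broadcasts of the zero word so that it
splits into chunks, and we simulate the chunks in order.

Fix a chunk, and suppose that all processors know the transcript before it. Let
$H$ be the set of processors who speak in the chunk, and let $h=|H|\le km$. One
member of $H$ is the \emph{leader}, in addition to its other duties. We append $k$
dummy layers in which the leader sends zero words, so that there are $N$ layers in
all. Let $Y=(Y_1,\dots,Y_N)$, with $Y_i\in\Gamma^m$, be their true contents. Let
$\sigma(i,u)$ be the speaker of the $u$th broadcast of layer $i$. The $u$th
broadcasts of all the layers form \emph{column} $u$.

The leader maintains a \emph{guess} $z=(z_1,\dots,z_j)$ for a prefix of $Y$. For a
guess with $j<N$ and a column $u$, we define three objects.
\begin{itemize}
\item The \emph{flag} of $P\in H$ is $1$ if there is a layer $i\le j$ with
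$\sigma(i,u)=P$ such that the $u$th word of $z_i$ is not what $P$ would send after
the words preceding it in $z$. Otherwise the flag is $0$.
\item The \emph{table} is the function $\Gamma^{u-1}\to\Gamma$ that gives the word
$\sigma(j+1,u)$ would send after $z$, for each value of the first $u-1$ words of
layer $j+1$.
\item The \emph{summary} is the OR of the flags of all $P\in H$, together with the
table.
\end{itemize}
The guess is a prefix of $Y$ exactly when the OR is $0$ in every column. In that
case the $m$ tables determine $Y_{j+1}$. One bit and one table for each column fit
into two $b$-bit words, because
\[
m\bigl(1+a2^{a(m-1)}\bigr)\le2a\,2^{2a(m-1)}\le2b .
\]

If $P$ speaks in column $u$ of one of the layers $1,\dots,j+1$, let
\[
d(P,u,j)=\min\{d\ge1:\;P=\sigma(j+1-d,u)\text{ or }P=\sigma(j+d,u)\},
\]
where layers outside $[N]$ are ignored. This is the distance from the end of the
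guess to the nearest turn of $P$ in that column. It is at most $\max(j,1)$.

In each step of Algorithm~\ref{alg:chunk}, every member of $H$ estimates the
summaries and relays them to the leader, who takes a vote. A relay hears each flag
only once per step. It improves its estimate by reusing earlier steps, and it
looks further back for processors whose turn is further away. Ties and invalid
messages are resolved by any fixed rule, and short messages are padded, so the
schedule is fixed.

\begin{algorithm}[H]
\caption{\textsc{SimulateChunk}}\label{alg:chunk}
Let $r=2\lceil km/h\rceil$. The leader's guess $z$ starts empty. In items 1(b) and
1(c), each processor uses the guess that it decoded in item 1(a) of the same step,
and $j$ is the number of layers in that guess.

\hrulefill
\begin{enumerate}
\item For each step $t=1,\dots,N$:
\begin{enumerate}
\item The leader sends $z$ and its length using $\Send_{4km}$.
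\item Each $P\in H$ sends a \emph{report} using $\Send_r$. For each column $u$,
the report contains the flag of $P$, and also the table if $P=\sigma(j+1,u)$.
\item Each $Q\in H$ estimates the summary of each column $u$ as follows. For every
$P$ who speaks in column $u$ of the first $j$ layers, it takes the majority of the
flags for column $u$ in the last $d(P,u,j)$ reports that it decoded from $P$. It
takes the OR of these majorities, and copies the table from the current report of
$\sigma(j+1,u)$. It then sends its $m$ estimates using $\Send_r$.
\item For each column, the leader adopts the most frequent of the $h$ estimates.
If some adopted OR is $1$, it deletes the last layer of $z$, if there is one.
Otherwise it appends the layer determined by the adopted tables.
\end{enumerate}
\item The leader sends the first $k$ layers of $z$ to all $n$ processors using
$\Send_{k^2m}$.
\end{enumerate}
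\end{algorithm}

Let $z^t$ be the leader's guess at the start of step $t$, and let $j_t\le t-1$ be
its number of layers. For $d=d(P,u,j_t)$, the \emph{window} of $(P,u)$ at step $t$
is $\{t-d+1,\dots,t\}$. It lies in $[N]$, since $d\le\max(j_t,1)\le t$.

\begin{lemma}\label{lem:window}
The flag of $P$ in column $u$ is the same for all guesses $z^{t'}$ with $t'$ in
the window of $(P,u)$ at step $t$.
\end{lemma}

\begin{proof}
Write $j=j_t$ and $d=d(P,u,j)$. A step adds or deletes at most one layer. So these
guesses have between $j-d+1$ and $j+d-1$ layers, and they agree on the first
$j-d+1$. By the definition of $d$, processor $P$ does not speak in column $u$ of
the layers $j-d+2,\dots,j+d-1$. Its flag therefore depends only on the common
part.
\end{proof}

The main step towards Theorem~\ref{thm:upper} is the following.

\begin{proposition}\label{prop:chunk}
Algorithm~\ref{alg:chunk} uses $O(k^2m)$ broadcasts. With probability at least
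$1-T^{-4}$, all processors learn $Y_1,\dots,Y_k$, whatever the adversary does.
\end{proposition}

\begin{proof}
Each of the $N$ steps uses $O(km+hr)=O(km)$ broadcasts, and the last message uses
$O(k^2m)$.

Call step $t$ \emph{good} if the leader adopts the true summary for $z^t$ in every
column, and \emph{bad} otherwise. Consider the distance from the guess to $Y$ in
the tree of all guesses. It starts at $N$. A good step lowers it by one, and a bad
step raises it by at most one. If at most $N/4$ steps are bad, the final distance
is at most $N/2=k$, so the final guess begins with $Y_1,\dots,Y_k$. It remains to
bound the probability that more than $N/4$ steps are bad.

Let $G$ be the set of steps in which the message of item 1(a) is jammed at some
member of $H$. Each step lies in $G$ independently, with probability at most
$hp^{800km}\le p^{200km}$. Hence
\begin{equation}\label{eq:G}
\Pr[\,|G|>N/32\,]\le2^Np^{200kmN/32}\le p^{3kmN}.
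\end{equation}

For $P,Q\in H$, let $\mathcal J(t,P,Q)$ be the event that in step $t$ the report
of $P$ is jammed at $Q$, or the estimates of $Q$ are jammed at the leader. Its
probability is at most $2p^{200r}\le p^{200km/h}$. Any collection of these events
with distinct pairs $(t,Q)$ is independent, since they involve disjoint sets of
receptions.

Say that $Q$ \emph{fails} on column $u$ at step $t$ if the estimate that the
leader decodes from $Q$ is not the true summary. We claim that there is then a
processor $P$, called a \emph{witness}, such that
\begin{equation}\label{eq:witness}
\begin{gathered}
\text{for at least half of the steps $t'$ in the window of $(P,u)$ at step $t$,}\\
\text{either $t'\in G$ or $\mathcal J(t',P,Q)$ holds.}
\end{gathered}
\end{equation}
The processor $P_0=\sigma(j_t+1,u)$ has window $\{t\}$. So it is a witness if
$t\in G$ or $\mathcal J(t,P_0,Q)$ holds. Otherwise $Q$ knows $z^t$, has the right
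table, and is decoded correctly by the leader. One of its majorities, say for $P$,
must then differ from the true flag. By Lemma~\ref{lem:window}, the flag that $Q$
decodes from $P$ at a step $t'$ of the window equals the true flag, unless
$t'\in G$ or that report is jammed at $Q$. This proves the claim.

Now suppose that more than $N/4$ steps are bad and that $|G|\le N/32$. For each
bad step $t$, choose a column $u_t$ whose adopted summary is wrong. At least $h/2$
processors fail on it. Let $B_Q$ be the set of bad steps $t$ at which $Q$ fails on
$u_t$. Then $\sum_Q|B_Q|\ge hN/8$.

For each $Q$, we cover $B_Q$ by windows. Take the latest step of $B_Q$ that is not
yet covered, choose a witness for it, select that witness's window, and repeat.
Each window ends at the step for which it was selected, so the windows selected
for $Q$ are disjoint. \emph{Mark} the pair $(t',Q)$ if $t'$ lies in a window
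selected for $Q$, with witness $P$, and $\mathcal J(t',P,Q)$ holds. By
\eqref{eq:witness}, the number of marked pairs is at least
\[
\sum_{Q\in H}\Bigl(\frac{|B_Q|}{2}-|G|\Bigr)\ge\frac{hN}{16}-\frac{hN}{32}
=\frac{hN}{32}.
\]

We record the following \emph{certificate}.
\begin{enumerate}
\item The sequence $(j_t)$, for which there are at most $3^N$ choices.
\item The sequence $(u_t)$, with $u_t=1$ at good steps, for which there are at
most $m^N$ choices.
\item For each pair $(t,Q)$, whether it is marked, and which of four cases it is
in. Either $t$ lies in no window selected for $Q$; or it lies in one and is not
its last step; or it is the last step of a selected window, of some length $d$,
with witness $\sigma(j_t+1-d,u_t)$; or the same with witness $\sigma(j_t+d,u_t)$.
\end{enumerate}
The number of certificates is at most
$(3m\cdot8^h)^N\le3^{3kmN}\le p^{-3kmN}$. A certificate determines the selected
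windows and their witnesses. It therefore names at least $hN/32$ events
$\mathcal J(t,P,Q)$ with distinct pairs $(t,Q)$, all of which hold. For a fixed
certificate this has probability at most $p^{200kmN/32}\le p^{6kmN}$. By a union
bound and \eqref{eq:G},
\[
\Pr[\text{more than $N/4$ steps are bad}]\le2p^{3kmN}=2p^{6k^2m}\le2T^{-6}.
\]
The events that we bounded depend only on which receptions are hit, so this holds
for every adversary.

Finally, the last message is jammed at some processor with probability at most
$np^{200k^2m}\le T^{-199}$. The total failure probability is at most
$3T^{-6}\le T^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run Algorithm~\ref{alg:chunk} on each of the $\lceil T/(km)\rceil\le T$ chunks. By
Proposition~\ref{prop:chunk}, a given chunk is the first to fail with probability
at most $T^{-4}$. By \eqref{eq:upparams}, the total length is
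$O(k^2m\lceil T/(km)\rceil)=O(kT)=O(T\lceil\sqrt{\Lambda/\rho}\,\rceil)$.
\end{proof}

\begin{corollary}\label{cor:main}
For all $T\ge2$, $0<p\le1/3$ and $1\le a\le b$, under erasure, substitution or
adversarial noise, the overhead is
\[
\Theta\left(\left\lceil
\sqrt{\frac{\log T}{\log(1/p)\,\bigl(1+(\log b)/a\bigr)}}\;
\right\rceil\right).
\]
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. If $c\Lambda/\rho\ge1$, the lower
bound follows from Theorem~\ref{thm:lower} with
$k=\lfloor\sqrt{c\Lambda/\rho}\rfloor$. Otherwise the expression is $O(1)$, and it
suffices to show that the overhead is at least $1$. For this, take $T$ processors
who each broadcast their own input word. Every one of them must speak in any
simulation.
\end{proof}

\end{document}
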